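\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{titlesec}
\titleformat*{\subsection}{\normalsize\itshape}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

\title{Effective Burnside Theorems for\\ Groups, Lie Algebras and Jordan Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract:} We show that the order of a finite $D$-generator group of prime power exponent $q$ is bounded by a tower of exponentials of height $3q$. This comes from a counting argument, given in Part A, which makes Zelmanov's theorems of Burnside type elementary and effective.

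In Part B, we apply it to groups and to Lie algebras with a polynomial identity, over any field. In Part C, we show that the nilpotency index of a $D$-generator Jordan algebra of nil index $n$ in characteristic zero is bounded by a tower of height four. Bounds follow for the Weyl modules of the Lie algebras $\widehat\fsl_2(J)$.
\end{small}

\section{Introduction}

Throughout, $\K$ is a field and $D\geq 2$ is an integer. We set $\exp_0(x)=x$ and $\exp_{h+1}(x)=2^{\exp_h(x)}$, and we call $h$ the {\it height} of the tower $\exp_h(x)$.

For a finitely generated Jordan algebra $J$, Lau and Mathieu \cite{LM} proved several finiteness theorems about the Lie algebra $\widehat\fsl_2(J)$ and its representations. They point out that their proofs depend on a deep theorem of Zelmanov \cite{Z79}: finitely generated Jordan algebras of bounded nil index are nilpotent. That theorem belongs to a family of finiteness results whose best known member is the solution of the restricted Burnside problem, due to Kostrikin \cite{Kos} for prime exponent and to Zelmanov \cite{Z91} for prime power exponent. For the whole family, one may ask:

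\medskip
\centerline{\it How large are the objects that these theorems prove to be finite?}
\medskip

For groups, the question has a long history, surveyed in \cite{VZ99}. Adian and Razborov \cite{AR} found a primitive recursive bound for prime exponent $p$. Vaughan-Lee and Zelmanov \cite{VZ} obtained towers of height $3^p$ for exponent $p$, and of height $q^{q^q}$ for prime power exponent $q$. Groves and Vaughan-Lee \cite{GV} improved the known bounds by simplifying one step of Zelmanov's proof. To our knowledge, every general bound published so far has height at least exponential in the exponent.

Part A contains two counting lemmas about graded bimodules. In Part B, we deduce from them that a linear height suffices.

\begin{thm}\label{groups} Let $q$ be a prime power. A finite group of exponent $q$ generated by $D$ elements has order at most $\exp_{3q}(\max(D,q))$.
\end{thm}

Towers cannot be avoided: for $q=p^k$, there are such groups of order at least $\exp_k(D)$, see Subsection \ref{lower}.

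Zelmanov \cite{Z17} later extended his theorem to Lie algebras with an arbitrary identity. We obtain the same bound in that setting, where we know of no earlier explicit estimate. The {\it commutators} in $x_1,\dots,x_D$ are the $x_i$ and all their iterated brackets.

\begin{thm}\label{lie} Let $\fg$ be a Lie algebra over $\K$, generated by $x_1,\dots,x_D$ and satisfying a nontrivial identity of degree $n$. Assume that $(\ad c)^m=0$ for every commutator $c$ in the $x_i$. Then $\fg$ is nilpotent and
$$\dim\fg\leq \exp_{3n}(\max(D,m)).$$
\end{thm}

In Part C, we return to Jordan algebras. Here the height no longer depends on the identity.

\begin{thm}\label{jordan} There is a constant $C=C(D)$ with the following property. Any Jordan algebra of characteristic zero which is generated by $D$ elements and satisfies $a^n=0$ is nilpotent of index at most $\exp_4(Cn^3)$.
\end{thm}

This makes Theorems 3 and 7 of \cite{LM} quantitative. The envelopes $\mathcal U_n(J)$, with their maps $\rho_n:J\to\mathcal U_n(J)$, and the Weyl modules $\Delta(n)$ are those of \cite{LM}.

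\begin{thm}\label{weyl} Let $J=\K\oplus J_+$ be an augmented Jordan algebra of characteristic zero, with $J_+$ generated by $D$ elements. For some $C=C(D)$ and all $n\geq 1$,
\begin{enumerate}
\item[(a)] $\mathcal U_n(J)$ is generated by the images of the monomials of degree at most $\exp_4(Cn^3)$, and
\item[(b)] $\dim\Delta(n)\leq\exp_5(Cn^3)$.
\end{enumerate}
\end{thm}

\noindent{\it About the proofs:} Finiteness is known in all four theorems. The bounds and the method are new. We use none of the theorems of Kostrikin and Zelmanov, and no sandwich elements. Theorems \ref{groups} and \ref{lie} require only the Poincar\'e-Birkhoff-Witt Theorem and three textbook facts about Lyndon words.

The idea is as follows. Let $\fg$ be a Lie algebra generating an associative algebra $A$, and let $B$ be the span of the maps $\fg\to A$, $x\mapsto axb$. Left multiplication, right multiplication and the substitutions $x\mapsto[y,x]$ are three commuting actions on $B$. An identity of degree $n$ induces an identity of degree $n-1$ on $B/BA_+$. So, by induction, $B$ has few generators for the right action alone. A dimension count then forces relations between the other two actions, and these yield a Capelli identity up to nilpotent ideals.

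Several ingredients have older sources. Isolating one variable to lower the degree of an identity is a classical device, used for instance in \cite[Section 3]{Z17}. The link between relations $\sum a_igb_i=0$ and Capelli polynomials comes from Martindale \cite{Ma} and Razmyslov \cite{Ra}. The use of Cramer's rule in Section \ref{proofjordan} is also in the spirit of \cite{Ra}. The arguments with greatest words follow Shirshov \cite[Chapter 5]{ZSSS}.

\vskip1cm
\centerline{\bf\Large PART A: Bimodules of finite width}

\section{Width and Capelli ideals}

\subsection{Conventions and notations}

A {\it graded algebra} is a unital associative algebra $A=\bigoplus_{i\geq0}A_i$ with $A_0=\K$. We set $A_+=\bigoplus_{i>0}A_i$. Ideals are two-sided unless otherwise stated.

In Part A, we fix a finite dimensional graded algebra $A$ and a finite dimensional graded vector space $X$. The space $\Hom_\K(X,A)$ is a graded $A$-bimodule, with $(a\beta b)(x)=a\,\beta(x)\,b$. We also fix a graded sub-bimodule
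$$B\subseteq\Hom_\K(X,A).$$

\subsection{Width}

We say that $B$ has {\it width} $P$ if it is generated, as a {\it right} $A$-module, by at most $P$ homogeneous elements $\beta_j$ whose degrees lie in $[0,P]$. Since $A_+$ is nilpotent, this holds whenever $B/BA_+$ has dimension at most $P$ and is concentrated in these degrees.

For $x\in X$, the space $B(x)=\{\beta(x)\mid\beta\in B\}$ is an ideal of $A$, and it equals $\sum_j\beta_j(x)A$. A homogeneous linear map $u:X\to X$ is {\it admissible} if $\beta\circ u\in B$ for all $\beta\in B$.

Let $I$ be a proper graded ideal. The image of $B$ in $\Hom_\K(X,A/I)$ again has width $P$, and admissible maps remain admissible. So our lemmas apply to all graded quotients of $A$.

\subsection{Capelli ideals}

Let $b=(b_1,\dots,b_r)$ be a tuple of homogeneous elements of $X$. The {\it Capelli ideal} $\mathcal C(b)$ is the span of the elements
\begin{equation}\label{capelli}
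\sum_{\sigma\in S_r}\sgn(\sigma)\,\gamma_1(b_{\sigma(1)})\cdots\gamma_r(b_{\sigma(r)}),\qquad \gamma_1,\dots,\gamma_r\in B.
\end{equation}
It is a graded ideal of $A$. The expression (\ref{capelli}) vanishes when two of the $b_i$ are equal. Viewed as a function of a single $b_i$, it belongs to $B$. If $b'$ is a subtuple of $b$, then $\mathcal C(b)\subseteq\mathcal C(b')$, as one sees by grouping the terms according to the positions of the other entries.

\section{Two counting lemmas}

Assume that $B$ has width $P\geq1$. Fix an integer $E\geq P$, and set
$$z=2^{-1/(2E)},\qquad e=2EP.$$
Then $z^{-E-P}\leq2$ and $Pz^e=P2^{-P}\leq\frac12$. The {\it weight} of a finite dimensional graded space $V$ is
$$|V|=\sum_i z^i\dim V_i.$$
It is additive in exact sequences. A nonzero graded quotient algebra of $A$ has weight at least $1$, and at most its dimension.

\subsection{An upper bound for the weight}

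\begin{lemma}\label{growth} Let $y_1,\dots,y_s\in X$ be homogeneous of degree at least $e$. Then
$$|A|\leq 2^s\dim\Big(A\Big/\sum_iB(y_i)\Big).$$
\end{lemma}

\begin{proof} Since $B(y_1)=\sum_j\beta_j(y_1)A$, we have $|B(y_1)|\leq Pz^e|A|\leq\frac12|A|$. Hence $|A|\leq2\,|A/B(y_1)|$. Repeat the argument with $y_2$ in $A/B(y_1)$, and so on.
\end{proof}

\subsection{The halving lemma}

\begin{lemma}\label{halving} Let $r=4P^2$, let $x\in X$ be homogeneous, and let $u_1,\dots,u_r$ be admissible maps with degrees in $[0,E]$. Set $b_i=u_i(x)$ and
$$Q=\{a\in A\mid a\,\mathcal C(b)=0\}.$$
Then $|A/Q|\leq\frac12|A|$.
\end{lemma}

\begin{proof} As the $u_i$ are admissible, there is a linear map
$$\Phi:\bigoplus_{i=1}^rA\longrightarrow\bigoplus_jB,\qquad (a_i)_i\longmapsto\Big(\sum_ia_i\,(\beta_j\circ u_i)\Big)_j.$$

\noindent{\it Step 1.} We show that $\ker\Phi\subseteq\bigoplus_iQ$. Let $(a_i)\in\ker\Phi$. The map $\beta\mapsto\sum_ia_i(\beta\circ u_i)$ is an endomorphism of the right $A$-module $B$. It kills the generators $\beta_j$, so it is zero. Evaluation at $x$ gives
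$$\sum_ia_i\,\beta(b_i)=0\quad\hbox{for all }\beta\in B.$$
Fix an index $l$, and take for $\beta$ the expression (\ref{capelli}) as a function of its $l^{th}$ argument. Then $\beta(b_i)=0$ for $i\neq l$, and $\beta(b_l)$ is the element (\ref{capelli}). Hence $a_l\in Q$.

\smallskip\noindent{\it Step 2.} Raise the degrees by $\deg u_i$ in the $i^{th}$ summand of the source, and lower them by $\deg\beta_j$ in the $j^{th}$ summand of the target. Then $\Phi$ preserves degrees. By Step 1, its image has weight at least $rz^E|A/Q|$. Since $|B|\leq P|A|$, its target has weight at most $P^2z^{-P}|A|$. Therefore
$$|A/Q|\leq\frac{P^2}{r}\,z^{-E-P}|A|\leq\frac12|A|.\qedhere$$
\end{proof}

\subsection{Nilpotency of the Capelli ideals}

\begin{proposition}\label{key} Let $y_1,\dots,y_s\in X$ be homogeneous of degree at least $e$, and assume that $\dim\big(A/\sum_iB(y_i)\big)\leq2^t$ for an integer $t$. Then
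$$\mathcal C(b)^{s+t+1}=0$$
for every tuple $b$ as in Lemma \ref{halving}.
\end{proposition}

\begin{proof} Consider the graded ideals $Q_k=\{a\mid a\,\mathcal C(b)^k=0\}$, with $Q_0=0$. In $A/Q_k$, the left annihilator of the image of $\mathcal C(b)$ is $Q_{k+1}/Q_k$. So Lemma \ref{halving} gives $|A/Q_{k+1}|\leq\frac12|A/Q_k|$. By Lemma \ref{growth}, we have $|A|\leq2^{s+t}$. Hence $|A/Q_{s+t+1}|<1$, which forces $1\in Q_{s+t+1}$.
\end{proof}

\vskip1cm
\centerline{\bf\Large PART B: Lie algebras and groups}

\section{Algebras of type $(D,m,n)$}

Let $m\geq2$ and $n\geq1$. Let $A$ be a graded algebra generated by elements $x_1,\dots,x_D$ of degree $1$, and let $\fg\subseteq A_+$ be the Lie algebra that they generate. We say that $A$ has {\it type} $(D,m,n)$ if
\begin{enumerate}
\item[(T1)] $c^m=0$ for every commutator $c$ in the $x_i$, and
\item[(T2)] there are scalars $\alpha_\sigma$, with $\alpha_{\rm id}=1$, such that
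$$\sum_{\sigma\in S_n}\alpha_\sigma\,y_{\sigma(1)}\cdots y_{\sigma(n)}=0\quad\hbox{for all }y_1,\dots,y_n\in\fg.$$
\end{enumerate}

\begin{theorem}\label{assoc} An algebra of type $(D,m,n)$ has dimension at most $\exp_{3n}(\max(D,m))$.
\end{theorem}

The proof occupies this section. The truncations $A/\bigoplus_{i>j}A_i$ have the same type, so we may assume that $A$ is finite dimensional.

We apply Part A with $X=\fg$ and $B=A\iota A$, where $\iota:\fg\to A$ is the inclusion. For homogeneous $y\in\fg$, the map $\ad y$ is admissible because $\iota\circ\ad y=y\iota-\iota y$.

\subsection{Lowering the degree of the identity}

\begin{lemma}\label{lowering} Let $n\geq2$. If all algebras of type $(D,m,n-1)$ have dimension at most $P$, then $B$ has width $P$.
\end{lemma}

\begin{proof} Set $f=\sum_{\sigma(n)=n}\alpha_\sigma\,y_{\sigma(1)}\cdots y_{\sigma(n-1)}$, and let $F$ be the span of the values of $f$ on $\fg$. Since $[\fg,F]\subseteq F$, the left ideal $I=AF$ is two-sided. The algebra $A/I$ has type $(D,m,n-1)$, so $\dim A/I\leq P$. Being generated in degree $1$, it is concentrated in degrees less than $P$.

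Now read (T2) as an identity between functions of $y_n$. The terms ending with $y_n$ give $f(y_1,\dots,y_{n-1})\,\iota$, and all other terms lie in $BA_+$. Thus $I\iota\subseteq BA_+$. As $B=A\iota+BA_+$, the graded space $B/BA_+$ is a quotient of $A/I$.
\end{proof}

\subsection{Lyndon words}

We order words of equal length in $x_1,\dots,x_D$ lexicographically. A word is {\it reducible} if its value in $A$ is a linear combination of smaller words of the same length. The irreducible words span $A$, and every factor of an irreducible word is irreducible.

A {\it Lyndon word} is a nonempty word which is strictly greater than all its nontrivial cyclic shifts. We need the following facts, for which see \cite[Theorem 5.1]{Re} and \cite[Section 7.2.1.1]{Kn}. These references use the opposite order.
\begin{enumerate}
\item[(L1)] A Lyndon word $w$ is the greatest word, with coefficient $1$, in the expansion of some commutator $[w]$.
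\item[(L2)] Every word is a product of powers of pairwise distinct Lyndon words.
\item[(L3)] A nonempty prefix of a Lyndon word has the form $v^jv'$, where $v$ is a Lyndon word, $j\geq1$, and $v'$ is a proper (possibly empty) prefix of $v$.
\end{enumerate}

By (L1) and (T1), the word $v^m$ is reducible for every Lyndon word $v$. Any word which is not a proper power has a cyclic shift which is Lyndon. Consequently:
\begin{enumerate}
\item[(L4)] A word with period $t$ and length at least $(m+1)t$ is reducible.
\end{enumerate}

We write $t\prec t'$ if neither of the words $t,t'$ is a prefix of the other and $t$ is smaller at the first position where they differ.

\begin{lemma}\label{prefixes} Let $\omega$ be an irreducible word of length $m^{r+1}$ which is a prefix of a Lyndon word. There are $r$ factorizations $\omega=w_it_i$, where the $w_i$ are Lyndon words and $t_1\prec t_2\prec\dots\prec t_r$.
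\end{lemma}

\begin{proof} For $1\leq i\leq r$, apply (L3) to the prefix of $\omega$ of length $m^{i-1}$. By irreducibility, the exponent $j$ is less than $m$. So $\omega$ has a Lyndon prefix whose length lies in $(m^{i-2},m^{i-1}]$. This gives $r$ distinct factorizations $\omega=w_it_i$.

Suppose that $t_j$ is a prefix of $t_i$, with $j\neq i$. It is also a suffix of $t_i$, so $t_i$ has a period less than $m^{r-1}$. But $t_i$ has length at least $(m^2-1)m^{r-1}\geq(m+1)m^{r-1}$, which contradicts (L4). Hence the $t_i$ are totally ordered by $\prec$, and we renumber them accordingly.
\end{proof}

\subsection{The induction step}

\begin{proposition}\label{step} If $B$ has width $P\geq\max(D,m)$, then $\dim A\leq\exp_3(6P^3)$.
\end{proposition}

\begin{proof} Set $r=4P^2$, $E=m^{r+1}$, $e=2EP$ and $k=2mD^e$. Call a word {\it initial} if it is an irreducible prefix, of length $E$, of a Lyndon word.

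\smallskip\noindent{\it Step 1.} We have $\mathcal C(b)^k=0$ for every tuple $b$ as in Lemma \ref{halving}.

Indeed, let $y_1,\dots,y_s$ be a basis of $\fg_e$, so that $s\leq D^e$. The ideal $\sum_iB(y_i)$ contains $\fg_j$ for all $j\geq e$. In the quotient, the image of $\fg$ is therefore spanned by at most $D^e$ commutators. By (T1) and the Poincar\'e-Birkhoff-Witt Theorem, the quotient has dimension at most $m^{D^e}\leq2^{(m-1)D^e}$. Now apply Proposition \ref{key}.

\smallskip\noindent{\it Step 2.} A word containing $kr$ disjoint occurrences of an initial word $\omega$ is reducible.

Write $\omega=w_it_i$ as in Lemma \ref{prefixes}, and set $b_i=[w_i]$. Each of these commutators involves the first letter $x$ of $\omega$. So $b_i=u_i(x)$, where $u_i$ is, up to sign, a product of adjoint maps, of degree less than $E$. Hence $\mathcal C(b)^k=0$ by Step 1.

For arbitrary words $g_1,\dots,g_r$, consider the homogeneous element
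$$\sum_{\sigma\in S_r}\sgn(\sigma)\,[w_{\sigma(1)}]\,t_1g_1\,[w_{\sigma(2)}]\,t_2g_2\cdots[w_{\sigma(r)}]\,t_rg_r$$
of the free associative algebra. Its value in $A$ lies in $\mathcal C(b)$. By (L1), the greatest word of the term indexed by $\sigma$ is
$$W_\sigma=w_{\sigma(1)}t_1g_1\cdots w_{\sigma(r)}t_rg_r.$$
Let $\sigma\neq{\rm id}$, let $i$ be the least index moved by $\sigma$, and set $j=\sigma(i)>i$. After a common prefix, $W_\sigma$ continues with $w_jt_i$, whereas $W_{\rm id}$ continues with $\omega=w_jt_j$. Since $t_i\prec t_j$, we get $W_\sigma<W_{\rm id}$.

So the greatest word of our element is $\omega g_1\omega g_2\cdots\omega g_r$, with coefficient $1$. A product of $k$ such elements vanishes in $A$, and the claim follows.

\smallskip\noindent{\it Step 3.} There are fewer than $D^E$ Lyndon words of length less than $E$, and none of them occurs to the $m^{th}$ power in an irreducible word. By (L2), an irreducible word of length $mED^E$ thus contains a Lyndon word of length at least $E$, and hence an initial word.

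There are at most $D^E$ initial words. By Step 2 and the pigeonhole principle, there is no irreducible word of length
$$N=krD^E\cdot mED^E=8m^2P^2E\,D^{2E(P+1)}.$$
Therefore $\dim A\leq D^N\leq2^{NP}$. Since $D,m\leq P\leq2^P$, we have
$$NP\leq8P^5E\,2^{3EP^2}\leq2^{4EP^2}\quad\hbox{and}\quad 4EP^2\leq4P^2\,2^{5P^3}\leq2^{6P^3}.$$
This proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{assoc}}

Set $P_1=\max(D,m)$ and $P_n=\exp_3(6P_{n-1}^3)$. The only algebra of type $(D,m,1)$ is $\K$. By Lemma \ref{lowering}, Proposition \ref{step} and induction, algebras of type $(D,m,n)$ have dimension at most $P_n$.

For $x\geq2$, we have $7\exp_3(x)^3\leq\exp_3(x+1)$ and $7x^3\leq\exp_3(x)$. The first inequality gives $7P_n^3\leq\exp_3(7P_{n-1}^3)$. With the second one, we obtain
$$P_n\leq\exp_{3n-3}(7P_1^3)\leq\exp_{3n}(P_1).\eqno\square$$

\section{Proof of Theorems \ref{groups} and \ref{lie}}

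\subsection{Proof of Theorem \ref{groups}}

We use the classical linearization of the law $g^q=1$. Let $q$ be a power of the prime $p$, and let $G$ be a finite group of exponent $q$ with generators $h_1,\dots,h_D$. The augmentation ideal $\fm$ of $\mathbb F_p[G]$ is nilpotent. So the graded algebra
$$A=\bigoplus_{i\geq0}\fm^i/\fm^{i+1}$$
has dimension equal to the order of $G$. It is generated by the classes $x_i$ of the $h_i-1$. By Theorem \ref{assoc}, it suffices to show that $A$ has type $(D,q,q)$.

We have $ghg^{-1}h^{-1}-1=[g-1,h-1]\,g^{-1}h^{-1}$. By induction, every commutator $c$ of degree $d$ in the $x_i$ is the class of an element $g-1\in\fm^d$ with $g\in G$. Since $(g-1)^q=g^q-1=0$, condition (T1) holds.

Let $c_1,\dots,c_q$ be commutators, represented by $y_i=g_i-1\in\fm^{d_i}$. Then
$$\sum_{S\subseteq\{1,\dots,q\}}(-1)^{q-\#S}\Big(\prod_{i\in S}(1+y_i)-1\Big)^q=0,$$
where the products are taken in increasing order. Expand the left side as a polynomial in the $y_i$. By inclusion-exclusion, only the monomials involving every $y_i$ survive. Those of length $q$ add up to $\sum_{\sigma\in S_q}y_{\sigma(1)}\cdots y_{\sigma(q)}$, and the longer ones lie in $\fm^{d_1+\dots+d_q+1}$. Hence
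$$\sum_{\sigma\in S_q}c_{\sigma(1)}\cdots c_{\sigma(q)}=0$$
in $A$. The commutators span $\fg$, so (T2) holds.\qed

\subsection{Proof of Theorem \ref{lie}}

We may assume that $\fg\neq0$ and $m\geq2$. After linearizing and renumbering the variables, $\fg$ satisfies an identity
$$\sum_{\sigma\in S_l}\alpha_\sigma\,\ad y_{\sigma(1)}\cdots\ad y_{\sigma(l)}\,(y_0)=0,$$
with $1\leq l<n$ and $\alpha_{\rm id}=1$. Let $A$ be the quotient of the free associative algebra on $D$ generators by the relations (T1) and (T2), with these coefficients. The ideal of relations is graded, so $A$ has type $(D,m,l)$. By Theorem \ref{assoc}, it is finite dimensional and $A_+$ is nilpotent.

The algebra $A$ acts on $\fg$ through the maps $\ad x_i$, and $\fg=\sum_iA\cdot x_i$. So $\fg$ is nilpotent, and $\dim\fg\leq D\dim A\leq\exp_{3n}(\max(D,m))$.\qed

\subsection{The lower bound}\label{lower}

We recall an observation of Newman, see \cite{VZ99}. Let $F_0$ be the free group of rank $d_0=D$, and set $F_{i+1}=F_i^p[F_i,F_i]$. By Schreier's formula, the ranks satisfy $d_{i+1}=1+p^{d_i}(d_i-1)\geq2^{d_i}$. So $F_0/F_k$ is a finite group of exponent $p^k$ and of order at least $\exp_k(D)$.

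The height needed for exponent $q=p^k$ therefore lies between $k$ and $3q$. We have not determined it. Is it $O(\log q)$?

\vskip1cm
\centerline{\bf\Large PART C: Jordan algebras}
\vskip.7cm

\noindent From now on, $\K$ has characteristic zero and $n\geq2$. We call a quantity {\it $h$-bounded} if it is at most $\exp_h(Cn^3)$, for some $C$ depending only on $D$. For $h\geq1$, sums and products of $h$-bounded numbers are $h$-bounded, and an $(h+1)$-bounded number raised to an $h$-bounded power is $(h+1)$-bounded.

\section{The width of a nil Jordan algebra}

\subsection{The multiplication envelope}

Let $J$ be a nonunital Jordan algebra generated by $x_1,\dots,x_D$ and satisfying $a^n=0$. To prove Theorem \ref{jordan}, it is enough to treat the truncations of the free algebra with this identity. So we assume that $J$ is finite dimensional and graded, with $\deg x_i=1$. Note that there are at most $(4D)^j$ nonassociative monomials of degree at most $j$ in the $x_i$.

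Let $A$ be the graded algebra generated by symbols $L_a$, linear in $a\in J$ and of the same degree as $a$, subject to the relations
\begin{enumerate}
\item[(M1)] $[L_a,L_{bc}]+[L_b,L_{ca}]+[L_c,L_{ab}]=0$,
\item[(M2)] $L_{(ab)c}+L_aL_cL_b+L_bL_cL_a=L_{ab}L_c+L_{bc}L_a+L_{ca}L_b$.
\end{enumerate}
These are linearizations of the Jordan identity, so $A$ acts on $J$ by multiplications. By (M2), the algebra $A$ is generated in degrees $1$ and $2$. The same relation shows:
\begin{enumerate}
\item[(M3)] Modulo shorter products, $L_{a_1}\cdots L_{a_l}$ is alternating in $a_1,a_3,\dots$ and also in $a_2,a_4,\dots$
\end{enumerate}
In particular, $A$ is finite dimensional. We apply Part A with $X=J$, and with $B$ the span of the maps
$$x\longmapsto a\,L_{ux}\,b,\qquad a,b,u\in A.$$
Every homogeneous $u\in A$ acts on $J$ as an admissible map.

For $K\geq1$, let $I_K=\sum_pB(p)$, where $p$ runs over the monomials with $K\leq\deg p<2K$. Any monomial of degree at least $K$ has the form $up$, with $u\in A$ and $p$ as above. So $I_K$ contains $L_a$ whenever $\deg a\geq K$. With (M3), this gives:
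\begin{enumerate}
\item[(M4)] Let $d=(4D)^K$. The algebra $A/I_K$ has dimension at most $4^d$, and it is concentrated in degrees less than $2dK$.
\end{enumerate}

We will see that $B/BA_+$ is essentially a {\it special} representation of $J^2$. This is why no induction on $n$ is needed.

\subsection{Special representations}

The next lemma is a quantitative form of Shirshov's theorem on special Jordan algebras \cite[Chapter 5]{ZSSS}.

\begin{lemma}\label{special} Let $s_1,\dots,s_d$ be elements of an associative algebra. Assume that $a^n=0$ for all $a$ in the Jordan subalgebra that they generate. Then every word of length $N\geq2^{Cn^3}$ in the $s_i$ is zero, where $C$ depends only on $d$.
\end{lemma}

\begin{proof} Fix a multidegree of total degree $N$. Order the letters so that a most frequent one, say $s$, is the greatest. Here a word is called reducible if it is a linear combination of smaller words of the same multidegree. It suffices to show that every word $w$ of the given multidegree is reducible.

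Call a word {\it good} if it begins with $s$ and ends with another letter. A good word is the greatest word of a multihomogeneous Jordan polynomial. Indeed, suppose that $v$ begins with $s$ and is the greatest word of $f$. Then, for any letter $t\neq s$ and any $j\geq0$, the word $vs^jt$ is the greatest word of $fs^jt+ts^jf$.

By the identity $a^n=0$ and its linearization, the following words are therefore reducible: $s^n$; the powers $v^n$ with $v$ good; and the products $v_1\cdots v_n$ of good words with $v_n\prec\dots\prec v_1$.

Suppose that $w$ is irreducible, and mark the first letter of each maximal run of $s$ in $w$. There are at least $N/(dn)$ marks. A factor which starts at a mark and stops just before another one is good.

Divide the marks into consecutive groups of $n$, and set $\lambda=2dn^2$. Discard a final incomplete group, the groups whose extreme marks are more than $\lambda$ apart, and those starting in the last $(n+1)\lambda$ letters. At least $N/\lambda-1-(n+1)\lambda$ groups remain. To each of them, attach the factor of length $(n+1)\lambda$ starting at its first mark. There are at most $d^{(n+1)\lambda}$ such words. For large $C$, one of them is therefore attached to $n+1$ groups, with disjoint occurrences.

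In this factor, consider the $n$ words of length $n\lambda$ starting at the marks of the group. If two of them coincide, then $w$ contains $v^n$, where $v$ is the good word between the two marks. Otherwise, for $1\leq i\leq n$, cut $w$ in the $i^{th}$ occurrence at the start of the $i^{th}$ greatest of these words. Make a last cut at the start of the $(n+1)^{st}$ occurrence. The pieces between the cuts are good words with $v_n\prec\dots\prec v_1$. In both cases $w$ is reducible, a contradiction.
\end{proof}

\subsection{A bound for the width}

Set $H=J^2$, and let $L_H=\{L_y\mid y\in H\}$.

\begin{lemma}\label{square} There is an integer $\kappa$, depending only on $D$, such that $J_j\subseteq H^2$ and $A_j\subseteq L_HA$ for all $j>\kappa$.
\end{lemma}

\begin{proof} In any Jordan algebra, (M2) with $a,b,c\in H$ shows that $H^3=H^2H$ is an ideal, and the quotient by $H^3$ is solvable. By Zhevlakov's theorem \cite[Chapter 4]{ZSSS}, a finitely generated solvable Jordan algebra is nilpotent. Applying this to the free Jordan $\mathbb Q$-algebra on $D$ generators, we find $\kappa_0=\kappa_0(D)$ such that $J_j\subseteq H^2$ for $j>\kappa_0$.

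By (M1), we have $L_aL_y\in L_HA$ for $a\in J$ and $y\in H^2$. Consider a product $L_{a_1}\cdots L_{a_l}$, where the $a_i$ are monomials, modulo $L_HA$ and shorter products. By (M3), it vanishes unless $a_1,a_3,\dots$ are distinct generators and $a_2,a_4,\dots$ have degree at most $\kappa_0$. By induction on $l$, we can take $\kappa=D+D\kappa_0$.
\end{proof}

\begin{proposition}\label{jwidth} The bimodule $B$ has a $2$-bounded width $P$.
\end{proposition}

\begin{proof} Let $W$ be the left $A$-module $B/BA_+$. For $u\in A$, let $[u]\in W$ be the class of the map $x\mapsto L_{ux}$. These classes form a subspace $V$ which generates $W$. Substituting $ux$ in (M2), first for $c$ and then for $a$, we obtain
$$[L_{ab}u]=L_{ab}[u],\qquad [L_cL_bu]+L_bL_c[u]=L_{bc}[u].$$
Hence $V$ is stable under $L_H$ and under all products $L_bL_c$. It follows that
$$W=V+\sum_iL_{x_i}V.$$
For $b,c\in H$, the two formulas give $L_cL_b+L_bL_c=L_{bc}$ on $V$. So $y\mapsto2L_y|_V$ is a homomorphism of Jordan algebras from $H$ to ${\rm End}(V)$, and $L_y^n=0$ on $V$ for all $y\in H$.

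By Lemma \ref{square}, the algebra $H$ is generated by the monomials $y$ with $2\leq\deg y\leq\kappa$. Moreover, $V$ is generated under the corresponding operators $L_y$ by the classes $[u]$ with $\deg u\leq\kappa$. By Lemma \ref{special}, all words of some $1$-bounded length in these operators vanish on $V$. So the degrees of $W$ are $1$-bounded, and $\dim W$ is $2$-bounded.
\end{proof}

\section{Proof of Theorems \ref{jordan} and \ref{weyl}}\label{proofjordan}

\subsection{The ideals $T_h$}

Set $r=4DP^2$ and $E=2^r$. For $1\leq h\leq r$, let $T_h$ be the sum of the ideals $\mathcal C(b)$, where $b$ runs over the $h$-tuples of monomials of degree at most $2^h$. The number of these tuples is at most $(4D)^{Er}$, which is $4$-bounded.

We will repeatedly use that a sum of $l$ ideals, each nilpotent of index at most $k$, is nilpotent of index at most $kl$.

\begin{lemma}\label{top} The ideal $T_r$ is nilpotent of $4$-bounded index.
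\end{lemma}

\begin{proof} Each $r$-tuple $b$ has a subtuple $b'$ of $4P^2$ monomials involving a common generator. This subtuple is as in Lemma \ref{halving}, and $\mathcal C(b)\subseteq\mathcal C(b')$.

Apply Proposition \ref{key}, taking for the $y_i$ the monomials which define $I_e$, where $e=2EP$. We have $s\leq(4D)^{2e}$, and by (M4) we can take $t=2(4D)^e$. As $e$ is $3$-bounded, $s+t+1$ is $4$-bounded.
\end{proof}

\subsection{Cramer's rule}

Modulo $T_{h+1}$, the algebra $J$ behaves like an algebra of dimension $h$. We will use two published results.
\begin{enumerate}
\item[(a)] {\it Albert's theorem} \cite[Chapter 4]{ZSSS}. A finite dimensional nil Jordan algebra is nilpotent. If its dimension is $h$, then any product of $h$ multiplication operators is zero, and so is every monomial of degree at least $2^h$.
\item[(b)] {\it The effective Nullstellensatz} \cite{Kol}. Let $\delta\geq3$, and consider an ideal generated by polynomials of degree at most $\delta$ in $v$ variables. If $g$ vanishes at its zeros over $\overline\K$, then it contains $g^{\delta^{v+1}}$.
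\end{enumerate}

\begin{lemma}\label{cramer} Let $p$ be a monomial with $E\leq\deg p<2E$, and let $1\leq h<r$. Then $(B(p)\,T_h)^\mu\subseteq T_{h+1}$, for a $4$-bounded integer $\mu$ independent of $p$ and $h$.
\end{lemma}

\begin{proof} It suffices to prove this with $T_h$ replaced by one of its summands $\mathcal C(b)$.

\smallskip\noindent{\it Step 1.} Call a tensor in $J^{\ot l}$ {\it null} if it is sent into $T_{h+1}$ by all the maps
$$a_1\ot\dots\ot a_l\longmapsto\gamma_1(a_{\pi(1)})\cdots\gamma_l(a_{\pi(l)}),\qquad\gamma_i\in B,\ \pi\in S_l.$$
A null tensor remains null if we permute its factors, tensor it with any tensor, or apply an element of $A$ to one factor. We write $\equiv$ for equality modulo null tensors.

Let $\Lambda=\sum_\sigma\sgn(\sigma)\,b_{\sigma(1)}\ot\dots\ot b_{\sigma(h)}$, and let $\Lambda_k(y)$ be the same tensor with $b_k$ replaced by $y$. Suppose that $y$ is a generator $x_l$ or a product $b_ib_j$. Then the alternation of $b_1\ot\dots\ot b_h\ot y$ is null, by the definition of $T_{h+1}$. Hence, for all $u\in A$,
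\begin{equation}\label{rule}
\Lambda\ot uy\equiv\sum_k\Lambda_k(y)\ot ub_k.
\end{equation}

\noindent{\it Step 2.} Let $R$ be the polynomial ring in the $v=h^3+Dh$ variables $\xi_{ij}^k$ and $\eta_l^k$. Make the free $R$-module with basis $\epsilon_1,\dots,\epsilon_h$ into an algebra, with distinguished elements $\tilde x_l$, by setting
$$\epsilon_i\epsilon_j=\sum_k\xi_{ij}^k\epsilon_k,\qquad\tilde x_l=\sum_k\eta_l^k\epsilon_k.$$
Define linear maps $\theta:R_s\to(J^{\ot h})^{\ot s}$ as follows. Set $\theta(\xi_{ij}^k)=\Lambda_k(b_ib_j)$ and $\theta(\eta_l^k)=\Lambda_k(x_l)$. Send a product of $s$ variables to the tensor product of their images, averaged over all orders of the $s$ blocks.

Let $f$ be a nonassociative monomial in the $\epsilon_i$ and the $\tilde x_l$, and let $\bar f\in J$ be the same monomial in the $b_i$ and the $x_l$. The coordinates $f_k$ of $f$ lie in $R_s$, where $s$ is the number of products in $f$ plus the number of letters $\tilde x_l$. Compute $\bar f$ from the inside out, using (\ref{rule}) at each of these $s$ steps, and then average over the orders of the blocks. We get
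\begin{equation}\label{coordinates}
\Lambda^{\ot s}\ot\bar f\equiv\sum_k\theta(f_k)\ot b_k.
\end{equation}

\noindent{\it Step 3.} The homogeneous $g\in R$ such that $\theta(g)\ot\Lambda\equiv0$ span a graded ideal $\mathfrak a$. Let $f$ be the commutative law, the linearized Jordan identity or the linearized nil identity, evaluated at some of the $\epsilon_i$. Then $\bar f=0$. Applying $\Lambda_j(\cdot)$ to the last factor of (\ref{coordinates}) gives $f_j\in\mathfrak a$ for all $j$.

These polynomials $f_j$ have degree at most $n+1$. A common zero of all of them is a nil Jordan algebra of dimension $h$ with $D$ distinguished elements. By Albert's theorem, the coordinates $p_k$ of $p(\tilde x_1,\dots,\tilde x_D)$ vanish there. Hence $p_k^\nu\in\mathfrak a$, where $\nu=(n+1)^{v+1}$.

\smallskip\noindent{\it Step 4.} Set $t=h\nu$, so that $\mathfrak a$ contains every product of $t$ of the $p_k$. Write (\ref{coordinates}) for $f=p$, in which case $s<4E$. Take its $t^{th}$ tensor power, average over the orders of the $st$ blocks, and tensor with $\Lambda$. This gives
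$$\Lambda^{\ot(st+1)}\ot p^{\ot t}\equiv\sum_{k_1,\dots,k_t}\theta(p_{k_1}\cdots p_{k_t})\ot\Lambda\ot b_{k_1}\ot\dots\ot b_{k_t}\equiv0.$$
So $(p\ot\Lambda)^{\ot(st+1)}$ is null, and therefore $(B(p)\,\mathcal C(b))^{st+1}\subseteq T_{h+1}$. The integer $st+1$ is $3$-bounded.
\end{proof}

\subsection{Proof of Theorem \ref{jordan}}

Let $p$ be a monomial with $E\leq\deg p<2E$. It has the form $ux_l$ with $u\in A$, so $B(p)\subseteq B(x_l)\subseteq T_1$. By Lemma \ref{cramer}, an inclusion $B(p)^j\subseteq T_h$ implies $B(p)^{2\mu j}\subseteq T_{h+1}$. Hence
$$B(p)^{(2\mu)^r}\subseteq T_r.$$
By Lemma \ref{top}, the ideal $B(p)$ is nilpotent of $4$-bounded index. There are at most $(4D)^{2E}$ such monomials $p$, so the same holds for $I_E$. By (M4), it also holds for $A_+$.

Since $A$ is generated in degrees $1$ and $2$, its top degree is $4$-bounded. As $J=\sum_lA\cdot x_l$, so is the top degree of $J$.\qed

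\subsection{Proof of Theorem \ref{weyl}}

We now use the notation of \cite{LM}. Thus $J=\K\oplus J_+$ is unital, and $J_+^{(n)}$ is the span of the $n^{th}$ powers in $J_+$. This space is an ideal \cite[Section 11.1]{LM}. By Theorem \ref{jordan}, it contains $J_+^N$ for a $4$-bounded integer $N$. This is also trivially true for $n=1$.

For (a), we may assume that $J$ is free. By \cite[Section 11.2]{LM}, the algebra $\mathcal U_n(J)$ is then generated by the image of any graded complement of $J_+^{(n+1)}$ in $J_+$. Such a complement lies in $4$-bounded degrees, which proves (a).

The module $\Delta(n)$ is spanned by the vectors $f(a_1)\cdots f(a_j)\,v$ with $j\leq n$, where $v$ is its generator and $f(a)=f\ot a$ is the lowering operator attached to $a\in J$. These operators commute, and $f(J_+^{(n)})\,v=0$ by \cite[Section 12.2]{LM}. Therefore
$$\dim\Delta(n)\leq\big(1+\dim J/J_+^{(n)}\big)^n\leq\big(2+(4D)^N\big)^n,$$
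which is $5$-bounded.\qed

\end{document}
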